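\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sD}{\mathsf D}
\newcommand{\sF}{\mathsf F}
\newcommand{\sh}{\mathsf h}
\newcommand{\st}{\mathsf t}
\newcommand{\fh}{\mathfrak h}
\newcommand{\HH}{\mathbb H}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{The Plasmon and the Energy Gap of the One-Component Charged Bose Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
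\maketitle

\begin{abstract}
L.~Foldy predicted in 1961 that the excitations of the charged Bose gas are plasmons, separated from the ground state by the plasma frequency. We prove two theorems on this prediction. The first holds at every density and in the thermodynamic limit: the oscillator strength of long-wave density fluctuations concentrates at exactly the plasma frequency. The second holds at high density $\rho$, in boxes of side up to $\exp(\rho^\vartheta)$: the energy-momentum spectrum agrees with Foldy's, eigenvalue by eigenvalue. In particular there is a gap, asymptotically at least the plasma frequency.
\end{abstract}

\section{Introduction and main results}

When Foldy \cite{Fo} applied Bogolubov's theory \cite{Bo} to charged bosons in a neutralizing background, he obtained two results. One was the ground state energy at high density. The other was the excitation spectrum. The lowest excitations of a neutral Bose gas are sound waves of arbitrarily small energy, and Foldy found that the Coulomb force turns them into plasmons with a gap. This is a basic instance of the mechanism described by Anderson \cite{An} in 1963.

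The energy formula is now a theorem. The lower bound is due to Lieb and Solovej \cite{LS} and the upper bound to Solovej \cite{So}. Their errors are proportional to the volume, so they do not locate individual eigenvalues. The subject of this paper is the spectrum.

We use Foldy's periodic formulation. Let $\Lambda=(\R/L\Z)^3$ and $\rho=N/L^3$. The Hamiltonian, acting on symmetric functions in $L^2(\Lambda^N)$, is
$$
H_N=-\frac12\sum_{i=1}^N\Delta_i+4\pi\sum_{i<j}G(x_i-x_j),\qquad
G(x)=L^{-3}\sum_{0\ne k\in(2\pi/L)\Z^3}\frac{e^{ikx}}{|k|^2}.
$$
Let $E_N$ be its lowest eigenvalue and $\Psi$ the normalized positive ground state. The plasma frequency is $\omega_{\rm p}=(4\pi\rho)^{1/2}$.

To probe the density on a length scale $R$, fix a real smooth function $\varphi\ne0$ supported in the unit ball and put $Y_R=\sum_i\varphi(x_i/R)$. The \emph{oscillator strength} of $Y_R$ in an energy interval $I$ is
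$$
f_R(I)=\frac{\bigl(Y_R\Psi,(H_N-E_N)\,1_I(H_N-E_N)\,Y_R\Psi\bigr)}{\frac12\rho R\int|\nabla\varphi|^2}.
$$
By the $f$-sum rule this is a probability measure.

\begin{thm}[The plasmon]\label{thm:plasmon}
For every $\rho>0$ and every $\varphi$ there is a constant $C$ such that, for all $R\ge C$ and all $L\ge10R$ with $N=\rho L^3$ an integer,
$$
\int(\lambda-\omega_{\rm p})^2\,df_R(\lambda)\le CR^{-1/6}.
$$
\end{thm}

The constant does not depend on $L$, so we may let $L\to\infty$ first. There is no condition on the strength of the coupling.

Theorem~\ref{thm:plasmon} does not exclude lower states that couple weakly to the density. At low density one expects such states, namely the shear modes of a Wigner crystal. Our second theorem excludes them at high density. Let $\lambda_1(p)\le\lambda_2(p)\le\dots$ be the eigenvalues of $H_N-E_N$ at total momentum $p$, counted with multiplicity. Let $\lambda^{\rm F}_j(p)$ be the corresponding eigenvalues of Foldy's Fock space Hamiltonian
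$$
H_{\rm F}=\sum_{k\ne0}\bigl(\omega_{\rm p}^2+|k|^4/4\bigr)^{1/2}\,a_k^*a_k .
$$

\begin{thm}[Foldy's spectrum]\label{thm:foldy}
There is $\vartheta>0$ with the following property. Given $M>0$, if $\rho$ is large enough and $\rho^{-1/4}\le L\le\exp(\rho^\vartheta)$, then
$$
|\lambda_j(p)-\lambda_j^{\rm F}(p)|\le\rho^{-\vartheta}\omega_{\rm p}
$$
for all $p$ and $j$ with $\min\{\lambda_j(p),\lambda_j^{\rm F}(p)\}\le M\omega_{\rm p}$. In particular, the gap above the ground state is at least $(1-\rho^{-\vartheta})\omega_{\rm p}$.
\end{thm}

Thus for $0<|p|\le\rho^{1/4}$ the plasmon is a simple eigenvalue, and the only one below $\frac32\omega_{\rm p}$. We also obtain Landau's criterion $\lambda_1(p)\ge(1-o(1))\omega_{\rm p}^{1/2}|p|$ for $|p|\le M\rho^{1/4}$. We have not been able to remove the upper bound on $L$ in Theorem~\ref{thm:foldy}. Whether the gap persists as $L\to\infty$ at fixed $\rho$ remains open.

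That the plasmon exhausts the $f$-sum rule is a standard statement in physics \cite{PN}. The derivations known to us (see \cite{MS,Ma}) assume properties of the infinite system, such as clustering or the existence of a dynamics. For fermions, plasmon eigenstates of an effective random phase Hamiltonian were obtained in \cite{CHN}. Formal corrections to Foldy's spectrum were computed in \cite{WM}.

Bogolubov's spectrum was first derived by Seiringer \cite{Se}, in the mean-field limit at fixed volume. Coulomb potentials are covered in that limit by \cite{LNSS}; for our model this corresponds to $L$ of order $\rho^{-1/4}$. Derezi\'nski and Napi\'orkowski \cite{DN} allow the side to be a small power of the density, for bounded integrable potentials. Dilute gases have been treated in the Gross--Pitaevskii regime \cite{BBCS} and somewhat beyond it \cite{BCS,Br}. Condensation in the thermodynamic limit was recently announced for hard spheres \cite{OA}.

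In Sect.~\ref{sec:add} we derive operator inequalities by comparing systems that differ by one particle. For the classical Coulomb gas, related estimates are obtained in \cite{Th} by moving particles.

In Sect.~\ref{sec:plasmon} we combine them with the equation of motion of the density and prove Theorem~\ref{thm:plasmon}.

In Sect.~\ref{sec:fields} we show that at high density the low-lying states have small electric field and nearly constant density everywhere in the box.

In Sect.~\ref{sec:trial} we solve the Schr\"odinger equation pointwise on such configurations, with an error that does not grow with the volume. The form of the solution is that of Bogolubov and Zubarev \cite{BZ}.

In Sect.~\ref{sec:spectrum} we use this solution to construct plasmon annihilation operators, and we prove Theorem~\ref{thm:foldy}. The commutation formula used there is the one for the Witten Laplacian, as in \cite{HS}.

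Two lemmas on spectral subspaces are proved in Appendix~\ref{sec:app}.

\section{The addition and removal of a particle}\label{sec:add}

From now on lengths are measured in units of $(16\pi\rho)^{-1/4}$ and energies in units of $\omega_{\rm p}$. We still call the side $L$, and we have $L\ge1$. The density becomes $n=N/L^3=(16\pi)^{-3/4}\rho^{1/4}$, and Foldy's dispersion relation becomes $\omega(k)=(1+|k|^4)^{1/2}$. At fixed $n$ and $L$ we consider $m$ particles, $N/2\le m\le N$, with
$$
H=\sum_{i=1}^m\bigl(-\Delta_i+\tau(x_i)\bigr)+V,\qquad V=\frac1{2n}\sum_{i<j}G(x_i-x_j).
$$
The external potential satisfies $|\tau|\le\beta\le1$. It is zero outside this section and the proof of Lemma~\ref{lm:tilt}. Constants in this section depend only on a positive lower bound for $n$.

Let $E_m$ be the ground state energy and $\Psi$ the positive ground state, and write $\av\cdot$ for expectation in $\Psi$. The operator $K=H-E_m$ is nonnegative on all of $L^2(\Lambda^m)$, without any symmetry, and
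\begin{equation}\label{eq:gsr}
(f\Psi,Kf\Psi)=\av{|\nabla f|^2}.
\end{equation}
For a function of the configuration, $\nabla$ is the gradient in all variables.

Fix a smooth radial probability density $\eta$ which is positive precisely on the open unit ball and has a smooth square root. Put $\eta_s=s^{-3}\eta(\cdot/s)$ and
$$
\mu=\frac1n\sum_i\delta_{x_i},\qquad\nu=\frac mN,\qquad\sigma=\mu-\nu,\qquad\phi=\tfrac12G*\mu,
$$
so that $-2\Delta\phi=\sigma$. A subscript $s$ on $\mu,\sigma,\phi$ denotes convolution with $\eta_s$, and $\phi^{(i)}$ is $\phi$ with particle $i$ omitted. We write $|x|$ for the distance on the torus; then $|\nabla^jG(x)|\le C_j|x|^{-1-j}$. By Newton's theorem,
\begin{equation}\label{eq:newton}
G-\eta_s*G=g_s-cs^2L^{-3}.
\end{equation}
Here $g_s\ge0$ is the periodization of a function supported in $|x|\le s$, and $g_s\ge c/s$ for $|x|\le s/2$. The same decomposition, with support in $|x|\le2s$, holds for $G_s=\eta_s*\eta_s*G$. This gives Onsager's bound (compare \cite{LN})
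\begin{equation}\label{eq:onsager}
V\ge n\int|\nabla\phi_s|^2-Cm\bigl(s^2+(ns)^{-1}\bigr),\qquad s\le1 .
\end{equation}

Adding a particle in the constant state shows that $E_{m+1}\le E_m+\beta$. Dropping a particle from the ground state and using \eqref{eq:onsager} shows that $E_{m+1}\ge E_m-\beta-Cn^{-2/3}$. Bounding the energy of particles $2,\dots,m$ below by $E_{m-1}$, we get the \emph{removal inequality}
\begin{equation}\label{eq:remove}
-\Delta_1+\phi^{(1)}(x_1)\le K+2\beta .
\end{equation}
Next let $h$ be a probability density on $\R^3$, with periodization $h^{\rm per}$, and let $y$ be a fixed point or $y=x_1$. The trial states $h^{\rm per}(x_{m+1}-y)^{1/2}\psi$ give the \emph{addition inequality}
\begin{equation}\label{eq:add}
-\int h(z)\phi(y+z)\,dz\le K+2\|\nabla\sqrt h\|_2^2+2\beta+Cn^{-2/3}.
\end{equation}

\begin{lm}\label{lm:local}
Let $\sD(y)=1+\int(1+|x-y|)^{-4}d\mu(x)$. Then
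$$
-\Delta_i\le C(K+1),\qquad\sD(y)\le C(K+1),\qquad\av{\sD(y)^q}\le C_q\quad(q\ge1).
$$
\end{lm}
\begin{proof}
Add \eqref{eq:remove} to \eqref{eq:add} with $h=\eta_s$, $s\ge1$, and $y=x_1$. By \eqref{eq:newton},
$$
-\Delta_1+\frac1{2n}\sum_{j\ge2}g_s(x_1-x_j)\le2K+Cs^2 .
$$
The case $s=1$ is the first claim. Multiplying by $s^{-3}$ and summing over $s=1,2,4,\dots$ gives $\sD(x_1)\le C(K+1)$.

Now use the IMS formula with $\chi_0^2=1/\sD(y)$ and $\chi_j^2=(1+|x_j-y|)^{-4}/(n\sD(y))$. The error is bounded because $|\nabla\log\chi_j|\le C$. The Cauchy--Schwarz inequality over cubes of unit size gives $\sum_{j\ge1}\chi_j^2\sD(x_j)\ge c(\sD(y)-1)^2/\sD(y)$, which proves the second claim. Testing it on $\sD(y)^{q/2}\Psi$ gives $\av{\sD^{q+1}}\le C_q\av{\sD^q}$.
\end{proof}

To handle close pairs we put, for any $|z|\le5$,
$$
\sh_i=\frac1n\sum_{j\ne i,\ |x_i-x_j|\le10}|x_i-x_j+z|^{-2}.
$$
Let $g>0$ satisfy $|\nabla\log g|\le C$, and let $\psi=f\Psi$. Hardy's inequality in $x_i$, on a ball around each $x_j$, followed by Lemma~\ref{lm:local} and \eqref{eq:gsr}, gives
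\begin{equation}\label{eq:kin}
\int g^2\Bigl(|\nabla_i\psi|^2+\frac{\sh_i}{\sD(x_i)}|\psi|^2\Bigr)\le C\av{g^2(|\nabla f|^2+|f|^2)}.
\end{equation}

For $R\ge1$ and a centre $y$, let $w$ be the periodization of $\exp(-\sqrt{1+|x-y|^2/R^2})$. Then $|\nabla w|\le w/R$, $|\Delta w|\le Cw/R^2$ and $\int w=CR^3$. Put $\cN=\int w\,d\mu$. The choices $g^2=w(x_i)/\cN$ and $g^2=w(x_i)\cN^q\sD(x_i)^2$ in \eqref{eq:kin} give
\begin{align}
\frac1n\sum_i\int\frac{w(x_i)}{\cN}\Bigl(|\nabla_i\psi|^2+\frac{\sh_i}{\sD(x_i)}|\psi|^2\Bigr)&\le C(\psi,(K+1)\psi),\label{eq:kin1}\\
\frac1n\sum_i\int w(x_i)\cN^q\bigl(|\nabla_i\Psi|^2+\sD(x_i)\sh_i\Psi^2\bigr)&\le C_qR^{3+3q},\qquad q\ge0.\label{eq:kin2}
\end{align}

\section{The plasmon at arbitrary density}\label{sec:plasmon}

In this section $m=N$, the weight $w$ is centred at the origin, and constants may depend on $n$ and $\varphi$. Write $Y=Y_R$. Since $\|K^{1/2}Y\Psi\|^2=nR\int|\nabla\varphi|^2$, Theorem~\ref{thm:plasmon} will follow from
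\begin{equation}\label{eq:goal}
\|K^{1/2}(K-1)Y\Psi\|\le CR^{0.41}.
\end{equation}

Let $\varphi_R=\varphi(\cdot/R)$, $v=\nabla\varphi_R$ and $S=\nabla^2\varphi_R$. Since $\Psi\in H^2$, the function $KY\Psi=[H,Y]\Psi$ is in the form domain, and
$$
K^2Y\Psi=\sum_i\bigl(4\nabla_i\cdot S(x_i)\nabla_i+\Delta^2\varphi_R(x_i)+2v(x_i)\cdot\nabla_iV\bigr)\Psi .
$$
We separate the distances below $r=R^{-3/5}$ from the rest.

For the kinetic term, let $\avg$ denote the average over unit vectors $e$. Put $S_e=\frac{15}2e\cdot Se-\frac32\tr S$, so that $\avg S_e\,e\otimes e=S$. Let $M_ef(x)=\int_0^1f(x+tre)\,dt$. Then $\nabla\cdot S\nabla=\st+\nabla\cdot\mathsf s$, where
\begin{align*}
\mathsf s&=\avg e\,(S_e-M_e^*S_eM_e)\partial_e,\\
\st f(x)&=\avg\partial_eM_e^*S_eM_e\partial_ef(x)\\
&=r^{-2}\avg\bigl(S_e(x)+S_e(x+re)\bigr)\bigl(f(x+re)-f(x)\bigr).
\end{align*}
The operator $\st$ is real, bounded and symmetric.

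For the potential term put $\Gamma(x,y)=(v(x)-v(y))\cdot\nabla G_r(x-y)$ and
\begin{align*}
F&=\frac1{2n}\sum_{i,j}\Gamma(x_i,x_j)+\sum_i\Delta^2\varphi_R(x_i)-Y,\\
\Xi&=\frac1{2n}\sum_{i\ne j}(v(x_i)-v(x_j))\cdot\nabla(G-G_r)(x_i-x_j).
\end{align*}
Then $(K^2-1)Y\Psi=\psi_1+\psi_2$, with
$$
\psi_1=\Bigl(F+4\sum_i\st_i\Bigr)\Psi,\qquad\psi_2=\Bigl(\Xi+4\sum_i\nabla_i\cdot\mathsf s_i\Bigr)\Psi .
$$
Applying $K^{1/2}(K+1)^{-1}$ we find
\begin{equation}\label{eq:split}
\|K^{1/2}(K-1)Y\Psi\|\le\|K^{1/2}\psi_1\|+\|(K+1)^{-1/2}\psi_2\| .
\end{equation}

We need one more property of the ground state. Let $\Psi^z$ be $\Psi$ with $x_1$ replaced by $x_1+z$. Since $\Delta\phi^{(1)}\le1/2$, we have for all $s>0$
\begin{equation}\label{eq:shift}
\avg\|K^{1/2}(\Psi^{se}-\Psi)\|^2=\avg\av{\phi^{(1)}(x_1-se)-\phi^{(1)}(x_1)}\le Cs^2 .
\end{equation}
Using Lemma~\ref{lm:local} and letting $s\to0$ gives $\|\nabla_1^2\Psi\|\le C$.

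We first estimate $\psi_2$. We have $|\Xi|\le CrR^{-2}\sum_iw(x_i)\sh_i$. Hence \eqref{eq:kin1} and \eqref{eq:kin2} give $\|(K+1)^{-1/2}\Xi\Psi\|\le CrR$. By \eqref{eq:kin1} again,
$$
\Bigl\|(K+1)^{-1/2}\sum_i\nabla_i\cdot\mathsf s_i\Psi\Bigr\|^2\le C\sum_i\int\cN|\mathsf s_i\Psi|^2 .
$$
Now $\|\mathsf sf\|_2\le CrR^{-2}\|f\|_{H^2(|x|\le2R)}$. By translation invariance the region $\cN\le R^{3.01}$ therefore contributes at most $Cr^2R^{2.01}$. In the remaining region we bound $|\mathsf s_i\Psi|$ by $CR^{-2}$ times an average of $|\nabla_i\Psi|$ over shifts of $x_i$ by at most $r$. By \eqref{eq:kin2} with $q$ large, this region contributes at most $C$. Thus
\begin{equation}\label{eq:psi2}
\|(K+1)^{-1/2}\psi_2\|\le CrR^{1.005}=CR^{0.405}.
\end{equation}

Next we estimate $\sum_{i,j}(\st_i\Psi,K\st_j\Psi)$. The functions $(\Psi^{re}-\Psi)/\Psi$ are invariant under simultaneous translation of all particles. By \eqref{eq:gsr} and \eqref{eq:shift} the terms with $i=j$ therefore sum to at most $Cr^{-2}R^{-1}$. For $i\ne j$,
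$$
2(\st_i\Psi,K\st_j\Psi)=\av{[\st_i,[H,\st_j]]}=\frac1{2n}\av{[\st_i,[G(x_i-x_j),\st_j]]}.
$$
The last operator is an average of shifts of $x_i$ and $x_j$. Their coefficients vanish unless $|x_i|,|x_j|\le2R$, and are bounded by $Cr^{-4}R^{-4}$ times a second difference of $G$ with steps of length $r$. This difference is at most $Cr^2|x_i-x_j|^{-3}$ when $|x_i-x_j|\ge4$. Otherwise it is at most $Cr$ times an average of $|x_i-x_j+z|^{-2}$ over points $|z|\le2r$. By Cauchy--Schwarz, Lemma~\ref{lm:local} and \eqref{eq:kin2},
\begin{equation}\label{eq:t}
\Bigl\|K^{1/2}\sum_i\st_i\Psi\Bigr\|^2\le Cr^{-4}R^{-1}(r+r^2\log R)\le CR^{0.8}.
\end{equation}

It remains to estimate $\|K^{1/2}F\Psi\|^2=\av{|\nabla F|^2}$. This is where the value of the plasma frequency enters. We have $\int\Gamma(x,y)\,dy=\eta_r*\eta_r*\varphi_R(x)+{\rm const}$, and the gradient of this cancels the term coming from $Y$. Hence
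$$
\nabla_jF=\int\nabla_x\Gamma(x_j,y)\,d\sigma(y)+O(R^{-2})1_{|x_j|\le2R}.
$$
In $\Gamma$ we split $G_r=(G_r-G_1)+G_1$. The first part contributes to $\nabla_jF$ a term whose square is at most $CR^{-4}w(x_j)(1+r^{-2}\sD(x_j)\sh_j)$. By \eqref{eq:kin2}, the sum of these over $j$ has expectation at most $Cr^{-2}R^{-1}$.

For the second part let $\mathsf E(y)$ be the $L^2$ norm of $\nabla\phi_1$ on the ball of radius $3$ around $y$. From \eqref{eq:onsager}, $E_N\le0$ and translation invariance we get $\av{\mathsf E(y)^2}\le C$. Also $|\nabla\mathsf E(y)|^2\le C\sD(y)$. Testing $\sD(x)\le C(K+1)$ on $\mathsf E(y)\Psi$ gives $\av{\sD(x)\mathsf E(y)^2}\le C$. Since $\nabla\phi=\nabla\phi_1+\frac12\nabla g_1*\mu$, it follows that
\begin{equation}\label{eq:DE}
\av{\sD(x)\Bigl(\int_{|z-y|\le2}|\nabla\phi(z)|\,dz\Bigr)^2}\le C\qquad\text{for all }x,y .
\end{equation}
Because $\sigma=-2\Delta\phi$, the contribution of $G_1$ at $x=x_j$ equals
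$$
2S(x)\,\eta*\nabla\phi_1(x)+2\int\nabla_y\bigl[\nabla^2G_1(x-y)(v(x)-v(y))\bigr]\cdot\nabla\phi(y)\,dy .
$$
For $|x|\le2R$ the kernel is bounded by $CR^{-2}(1+|x-y|)^{-3}\min\{1,R/|x-y|\}$. For $|x|>2R$ it is bounded by $CR^{-2}|x|^{-3}1_{|y|\le R}$. The $y$-integrals of these bounds are at most $CR^{-2}(1+|x|/R)^{-3}\log R$. By \eqref{eq:DE} this part contributes at most $CR^{-1}\log^2R$ to $\av{|\nabla F|^2}$.

Altogether $\av{|\nabla F|^2}\le CR^{0.2}$. Inserting this, \eqref{eq:psi2} and \eqref{eq:t} into \eqref{eq:split} proves \eqref{eq:goal}, and hence Theorem~\ref{thm:plasmon}.

\section{The exclusion of large fields}\label{sec:fields}

In the rest of the paper we fix an integer $M\ge5$ and let $N-M-5\le m\le N$. We write $\cH_m$ for the symmetric subspace of $L^2(\Lambda^m)$. We put
$$
\ell=\log N,\qquad\eps=n^{-1/1000},
$$
and assume that $\ell\le n^{c_0}$ and that $n$ is large, depending on $M$. Finitely many powers $\ell^C$ will occur, with exponents independent of $M$. We take $c_0$ so small that all of them are below $\eps^{-1/100}$. A quantity is \emph{negligible} if it is $O(N^{-q})$ for every $q$ as $n\to\infty$, uniformly in $L$.

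We measure the fields by
$$
\|\sigma\|_*=C_0\max\Bigl\{\|\nabla\phi_1\|_\infty,\ \max_{\kappa\in\Z^3,\,|\kappa|\le N^{12}}\|(\eta e^{i\kappa\cdot})*\sigma\|_\infty\Bigr\},
$$
where the absolute constant $C_0\ge1$ will be chosen in Sect.~\ref{sec:trial}.

\begin{prop}\label{prop:fields}
Let $H'$ be a Schr\"odinger operator on $\cH_m$ with ground state energy $E'$, and suppose that $H'-E'\ge\frac12K-1$. For each fixed $t>0$, the operator $1(\|\sigma\|_*>t\eps)\,1(H'\le E'+M+1)$ has negligible norm.
\end{prop}

The proof rests on two operator inequalities.

\begin{lm}\label{lm:pot}
Let $\cM=1+\|\phi_1\|_\infty$. Then $\cM\le C(K+\ell^2)$ and $\av{\cM^2}\le C\ell^4$. This also holds in the presence of $\tau$.
\end{lm}
\begin{proof}
By \eqref{eq:newton} we have $\phi\ge\phi_1-C\ge-C\cM$. Since $\eta*\phi\le\cM$, the integral of $|\phi|$ over any unit ball is at most $C\cM$. Hence $\sD$ and the first two derivatives of $\phi_1$ and $\phi_3$ are bounded by $C\cM$. For fixed $y$ we have $\sum_i|\nabla_i\phi_1(y)|^2\le C\sD(y)/n$, and so $|\nabla\cM|^2\le C\cM/n$.

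Consider the following family $t_\theta$ of at most $CN$ functions: the constant $1$, the functions $\phi_3(x_j)_+$, and the functions $(-\phi_1(y))_+$ for $y$ in a grid of small fixed spacing. They satisfy $|\nabla t_\theta|\le C\cM$. We claim that $\max t_\theta\ge c\cM$.

At a maximum point $y$ of $\phi_1$ we have $\mu_1(y)\ge\nu$. Thus $|x_j-y|\le1$ for some $j$, and $\eta(\cdot-y)\le C\eta_3(\cdot-x_j)$. Let $\cM_-=1+\max(-\phi_1)_+$. Since $\phi+C\cM_-\ge0$, we get $\max\phi_1\le C(\phi_3(x_j)_++\cM_-)$. Restricting the maximum in $\cM_-$ to the grid changes it by a small multiple of $\cM$. This proves the claim.

Use the IMS formula with $\chi_\theta^2=t_\theta^{2\ell}/\sum_{\theta'}t_{\theta'}^{2\ell}$. By \eqref{eq:newton}, \eqref{eq:remove} and \eqref{eq:add} we have $\chi_\theta(K+C)\chi_\theta\ge\chi_\theta^2t_\theta$. H\"older's inequality and $(CN)^{1/\ell}\le C$ give $\sum\chi_\theta^2t_\theta^{-2}\le C\cM^{-2}$. Therefore $\sum|\nabla\chi_\theta|^2\le C\ell^2$ and, by Jensen's inequality, $\sum\chi_\theta^2t_\theta\ge c\cM$. This proves the operator inequality. Testing it on $\cM^{1/2}\Psi$ gives the moment bound.
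\end{proof}

\begin{lm}\label{lm:tilt}
Let $R=\eps^{-3}$ and $\beta=R^{-20}$. Let $Y$ be a component of $\nabla\phi_1(y)$, or the real or imaginary part of $(\eta e^{i\kappa\cdot})*\sigma(y)$ with $|\kappa|\le R$. Then
$$
\pm Y\le C(\beta n)^{-1}K+C\ell^2R^{-1/2}.
$$
\end{lm}
\begin{proof}
We have $Y=\int h\,d\sigma$ with $|h|\le C$. Take $\tau=\mp c\beta h$, and let $\Psi$ be the ground state in this external potential. By the variational principle it is enough to show that $\av{|Y|}\le C\ell^2R^{-1/2}$.

Centre $w$ at $y$ and put $r=R^{-20}$. For $|z|,|z'|\le1$ we have
\begin{equation}\label{eq:smear}
\av{\frac1n\sum_iw(x_i+z')(\phi^{(i)}+\tau)(x_i+z)}=\av{\int w(\cdot+z')\phi_r(\cdot+z)\mu_r}+O(R^{-10}).
\end{equation}
To see this, write $\phi=\phi_1+\frac12g_1*\mu-{\rm const}$. The smearing changes the term with $\phi_1$ by at most $Cr\av{\cM\cN}$. It changes the terms of $g_1$ with $i\ne j$ by at most $CrR^3$, by \eqref{eq:kin2}. It adds self-interactions of size $CR^3/(nr)$. The term with $\tau$ is $O(\beta R^3)$.

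Let $T=n^{-1}\sum_i\int w(x_i)|\nabla_i\Psi|^2$. Multiply the eigenvalue equation by $w(x_1)\Psi$, and bound the energy of the other particles below by $E_{m-1}\ge E_m-\beta$. With \eqref{eq:smear} this gives $T+\av{\int w\phi_r\mu_r}\le CR$. Now
$$
\int w\phi_r\mu_r=\nu\int w\phi_r+2\int w|\nabla\phi_r|^2-\int\phi_r^2\Delta w .
$$
The addition inequality gives $\av{\int w\phi_r}\ge-CR$. Lemma~\ref{lm:pot} and $g_1\in L^2$ give $\av{\int w\phi_r^2}\le C\ell^4R^3$. Hence
\begin{equation}\label{eq:first}
T+\av{\int w|\nabla\phi_r|^2}\le C\ell^4R .
\end{equation}

We gain a further factor $R^{-2}$ by taking differences. For $|z|\le1$ let $\Psi^\pm$, $H^\pm$ and $v^\pm$ be $\Psi$, $H$ and $(\phi^{(1)}+\tau)(x_1)$ with $x_1$ replaced by $x_1\pm z/2$. Test $H^++H^--2E_m\ge0$ on $w(x_1)^{1/2}(\Psi^+-\Psi^-)$. The result is
$$
\int w(x_1)(v^+-v^-)\bigl((\Psi^+)^2-(\Psi^-)^2\bigr)\le2\int|\nabla\sqrt w(x_1)|^2(\Psi^+-\Psi^-)^2 .
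$$
Write $\delta_zF=F(\cdot+z/2)-F(\cdot-z/2)$. By \eqref{eq:smear} the last inequality gives
$$
\av{\int w\,\delta_z\phi_r\,\delta_z\mu_r}\le C|z|^2R^{-2}T+CR^{-10}.
$$
Since $\delta_z\mu_r=-2\Delta\delta_z\phi_r$, integration by parts and \eqref{eq:first} yield
\begin{equation}\label{eq:second}
\av{\int w|\delta_z\nabla\phi_r|^2}\le C\ell^4|z|^2R^{-1}+CR^{-10}.
\end{equation}

Suppose that $Y$ is of the first kind. The field $F=\eta*\nabla\phi_r$ differs from $\nabla\phi_1$ by at most $Cr\cM$. Sobolev's inequalities give
$$
|F(y)|^2\le C\int w\bigl(R^{-2}|F|^2+|\nabla F|^2+|\nabla^2F|^2\bigr).
$$
Derivatives of $\eta$ have integral zero. By \eqref{eq:first} and \eqref{eq:second} the right side therefore has expectation at most $C\ell^4/R$.

If $Y$ is of the second kind, then $h$ is supported near $y$ and $|\nabla^jh|\le CR^j$. Up to an error $CrR\,\sD(y)$, we have $Y=2\int\nabla h\cdot\nabla\phi_r$. Replace $\nabla h$ by difference quotients with step $R^{-3}$, and move the differences onto $\nabla\phi_r$. The error of the replacement is bounded by \eqref{eq:first}, and the resulting term by \eqref{eq:second}. Both have expectation at most $C\ell^2R^{-1/2}$.
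\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fields}]
We use Lemma~\ref{lm:agmon}, and write $[s]=\min\{1,s_+\}$. The choice $S=[\cM\ell^{-3}-1]$, $B=c\ell^3$ shows that the region $\cM\ge2\ell^3$ is negligible.

Let $Y$ be as in Lemma~\ref{lm:tilt}, but with any $|\kappa|\le N^{12}$. For fixed $t'>0$ take
$$
S=[3-\cM\ell^{-3}]\,[\pm Y/(t'\eps)-1].
$$
Then $|\nabla S|^2\le C\ell^3(1+|\kappa|^2)/(n\eps^2)$, where $\kappa=0$ if $Y$ is of the first kind. For $|\kappa|\le R$, Lemma~\ref{lm:tilt} allows $B=c\beta n\eps$.

For $|\kappa|>R$, let $\psi$ be normalized and supported in $\{S>0\}$. Integrate by parts against $e^{i\kappa x}$ and use \eqref{eq:kin} with $g^2=(1+|x_i-y|)^{-4}$. This gives
$$
t'\eps\le|(\psi,Y\psi)|\le C\ell^3|\kappa|^{-1}(\psi,(K+1)\psi)^{1/2},
$$
which allows $B=c\eps^2|\kappa|^2\ell^{-6}$.

In both cases the region $|Y|\ge2t'\eps$ is negligible. The suprema over $y$ in $\|\sigma\|_*$ may be taken over a grid of spacing $N^{-C}$, up to an error $o(\eps)$. This leaves only $N^C$ functions $Y$, and the proposition follows.
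\end{proof}

\section{The trial state construction}\label{sec:trial}

We look for a solution of the form $\Phi=e^{-U}$, with $U=n\,\cU(\sigma)$ and $\cU$ a polynomial that does not depend on $m$. Let $\zeta$ be smooth and radial, with $0\le\zeta\le1$, $\zeta=1$ for $|k|\le1$ and $\zeta=0$ for $|k|\ge2$. Define functions $u$ and $\widetilde G$ of mean zero, and a multiplier $\tilde\omega$, by
$$
\tilde\omega=|k|^2+(\omega-|k|^2)\zeta(k/N^8),\qquad\hat u=\frac{\tilde\omega-|k|^2}{2|k|^2},\qquad\widehat{\widetilde G}=4|k|^2(\hat u+\hat u^2).
$$
Then $0\le\widehat{\widetilde G}\le|k|^{-2}$, with equality on the right for $0<|k|\le N^8$. Hence $\|G-\widetilde G\|_2\le CN^{-4}$. Let $\widetilde H$ be $H$ with $G$ replaced by $\widetilde G$. By Sobolev's inequality and Lemma~\ref{lm:local},
\begin{equation}\label{eq:uv}
\pm(H-\widetilde H)\le N^{-1}(K+1).
\end{equation}

For a polynomial $F(\sigma)$, let $F'(x)$ and $F''(x,y)$ be its derivatives with respect to $\mu$. They have mean zero. Put $\tr F(x)=\nabla_x\cdot\nabla_yF''(x,y)|_{y=x}$ and
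\begin{align*}
B_0(F_1,F_2)&=\int\nabla F_1'\cdot\nabla F_2'\,dx,&B_1(F_1,F_2)&=\int\nabla F_1'\cdot\nabla F_2'\,d\sigma,\\
\mathcal TF&=\int\tr F\,(dx+d\sigma),&\cO F&=\int\tilde\omega F'\,d\sigma .
\end{align*}
We take $\cU=\cU_2+\cV$ with $\cU_2=\frac12\int u*\sigma\,d\sigma$. Since $\nabla_iU=\nabla\cU'(x_i)$ and $\Delta_iU=\Delta\cU'(x_i)+n^{-1}\tr\cU(x_i)$, a direct calculation gives
\begin{align}
\Phi^{-1}\widetilde H\Phi={}&-\nu\sum_k|k|^2\hat u^2+n\Bigl(-\cO\cV-B_0(\cV,\cV)-B_1(\cU,\cU)+\frac1n\mathcal T\cV\Bigr)\nonumber\\
&+n(1-\nu)\Bigl(B_0(\cU,\cU)-\frac1n\int\tr\cV\,dx\Bigr).\label{eq:locen}
\end{align}
We cancel the first bracket to order $J=\lceil\ell\rceil$ by setting $\cV=\sum_{j=3}^J\cU_j$, where
\begin{equation}\label{eq:rec}
\cU_j=\cO^{-1}\Bigl(-\sum_{\substack{a+b=j+1\\a,b\ge2}}B_1(\cU_a,\cU_b)-\sum_{\substack{a+b=j+2\\a,b\ge3}}B_0(\cU_a,\cU_b)+\frac{1_{j\ge4}}n\mathcal T\cU_{j-1}\Bigr).
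\end{equation}
Here $\cO^{-1}$ divides a product of Fourier coefficients $\prod\hat\sigma(k_a)$ by $\sum\tilde\omega(k_a)$, and it annihilates constants. The $\cU_j$ are real and translation invariant.

\subsection{Estimates on the expansion}

Our norms are modelled on Feichtinger's algebra \cite{Fe}. Let $h$ have Fourier support in $\kappa+[-1,1]^3$, with $\kappa\in\Z^3$. Then
\begin{equation}\label{eq:band}
\|f(-i\nabla)h\|_1\le C\|f\|_{C^4(\kappa+[-3/2,3/2]^3)}\|h\|_1,\qquad|h|\le C|h|*(1+|\cdot|)^{-10}.
\end{equation}
We call $h$ an \emph{atom} of frequency $\kappa$ if $\|e^{-t\tilde\omega}h\|_1\le e^{-ct(1+|\kappa|)^2}$ for all $t\ge0$. For small $c$, \eqref{eq:band} shows that every such $h$ is $C\|h\|_1$ times an atom. Translations and the maps $e^{ct(1+|\kappa|)^2}e^{-t\tilde\omega}$ preserve atoms.

Let $\xi_0=\sigma$ and $\xi_\alpha=\partial_\alpha G*\sigma$ for $\alpha=1,2,3$. Since $\hat\eta>0$ for $|k|<\pi$, we may divide by $\hat\eta(k-\kappa)$ in \eqref{eq:band}. For the frequencies of $\xi_\alpha$ near zero we use the term $\nabla\phi_1$ of the norm. We can thus fix $C_0$ so that
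$$
\|h*\xi_\alpha\|_\infty\le\|\sigma\|_*\qquad\text{for all atoms with }|\kappa|\le N^{12}.
$$
Write $h*\xi_\alpha=h^\alpha*\mu$, with $h^\alpha$ of mean zero. Then $\|h^\alpha\|_2\le C$, because $|k|^{-2}$ is locally integrable. Each component of $\nabla h^\alpha$ is $C\ell(1+|\kappa|)$ times an atom. The factor $\ell$ comes from $|\nabla^2G|\le C|x|^{-3}$.

A \emph{monomial} of degree $d\ge0$ is an expression $\int_\Lambda\prod_{a=1}^d(h_a*\xi_{\alpha_a})(x)\,dx$ formed with atoms $h_a$. We give it the weight $\eps^d\max_a(1+|\kappa_a|)^s$, or $1$ if $d=0$. We allow $d\le2J$ and $|\kappa_a|\le N^{12}$. The norm $\|F\|_{(s)}$ is the infimum of the weighted sum of the absolute values of the coefficients, over all expansions of $F$ in monomials. Thus $|F|\le L^3\|F\|_{(0)}$ when $\|\sigma\|_*\le\eps$. We claim that
\begin{gather}
\|\cU_2\|_{(1)}\le C\ell\eps^2,\qquad\|\cO^{-1}F\|_{(2)}\le C\|F\|_{(0)},\nonumber\\
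\|B_i(F_1,F_2)\|_{(0)}\le\ell^C\eps^{i-2}\|F_1\|_{(1)}\|F_2\|_{(1)},\qquad\|\mathcal TF\|_{(0)}\le\ell^C\eps^{-2}\|F\|_{(2)}.\label{eq:alg}
\end{gather}
We prove and use these bounds monomial by monomial. In the expansions generated by \eqref{eq:rec}, $\cU_j$ has degree at most $j$ and frequencies at most $3^jN^8$. So we never leave the allowed range.

For the first bound use a smooth partition $\sum_\kappa\theta(k-\kappa)^2=1$. Express the pieces near $k=0$ through $\xi_1,\xi_2,\xi_3$. Express the others, where $\hat u\sim|k|^{-4}$, through $\xi_0$. The second bound follows from
$$
\cO^{-1}\int\prod_a(h_a*\xi_{\alpha_a})=\int_0^\infty dt\int\prod_a(e^{-t\tilde\omega}h_a*\xi_{\alpha_a}).
$$
For the third, note that for a monomial $\nabla F'(y)=\sum_a\int g_a(x-y)P_a(x)\,dx$. Here $g_a=-\nabla h_a^{\alpha_a}$, and $P_a$ is the product of the other factors. Marking the second monomial by bars, we get
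$$
B_1=\sum_{a,b}\int dz\int dx\,P_a(x)\bar P_b(x+z)\,\bigl((g_a\cdot\bar g_b(\cdot+z))*\sigma\bigr)(x).
$$
The function $g_a\cdot\bar g_b(\cdot+z)$ splits into a bounded number of multiples of atoms, and the integral over $z$ of its $L^1$ norm is at most $\|g_a\|_1\|\bar g_b\|_1$. For $B_0$ replace $\sigma$ by $1$. Finally, in $\mathcal TF$ two factors of a monomial are replaced by $(g_a\cdot g_b)*(1+\sigma)$, and $\|g_a\cdot g_b\|_1\le C\|g_a\|_1\|g_b\|_1$. This proves \eqref{eq:alg}.

Put $s_2=\eps^{-2}\|\cU_2\|_{(1)}$, and $s_j=\eps^{-j}\|\cU_j\|_{(2)}$ for $j\ge3$. Since $1/n\le\eps^3$, there is $Q=\ell^C$ such that $s_2\le Q$ and $s_j\le Q\max\{s_as_b,s_{j-1}\}$, with $a,b$ as in \eqref{eq:rec}. By induction $s_j\le Q^{5j-11}$ for $j\ge3$. Hence
$$
\|\cV\|_{(2)}\le\ell^C\eps^3,
$$
and the nonconstant part of the first bracket in \eqref{eq:locen} has norm at most $(\ell^C\eps)^J\le N^{-2}$.

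Let $E^*$ be the value of the right side of \eqref{eq:locen} at $\sigma=0$. Using $n(1-\nu)L^3=N-m$, we conclude that
\begin{equation}\label{eq:W}
W=\Phi^{-1}\widetilde H\Phi-E^*\quad\text{satisfies}\quad|W|\le\eps\quad\text{when }\|\sigma\|_*\le\eps .
\end{equation}
At fixed $N$ and $m$, the number $E^*$ is a finite sum of continuous functions of $L$. For $L=1$ we have $|E^*|\le\sum_{k\ne0}(16|k|^6)^{-1}+\ell^C\eps\le1/100$.

When $\|\sigma\|_*\le\eps$, the mass of $\mu$ in unit balls is bounded. Differentiating the monomials, and using \eqref{eq:band} and $\|h^\alpha\|_2\le C$, we then get
\begin{gather}
|\nabla\cU'(x)|+|\nabla^2\cV'(x)|+\int|\nabla_x\nabla_y\cV''(x,y)|\,d\mu(y)\le\ell^C\eps,\label{eq:ker1}\\
|\cU''(x,y)|+\int|\nabla_y\cU''(x,y)|^2\,d\mu(y)\le\ell^C.\label{eq:ker2}
\end{gather}
On the same set, the derivatives of $U$ and $W$ of any fixed order are bounded by powers of $N$.

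\subsection{The modified Hamiltonian}

Put $\Theta=\max\{\eps^{-1}\|\sigma\|_*,\ \eps^{-1/2}\|\cU'\|_\infty\}$. By \eqref{eq:ker2}, adding or removing a particle changes $\Theta$ by $o(1)$ as long as $\Theta\le0.9$. Our cutoff functions in $\|\sigma\|_*$ and $\Theta$ are indicator functions mollified on a scale $N^{-C}$. They are symmetric and translation invariant, and their derivatives are bounded by powers of $N$.

Let $\chi_0$ be such a cutoff, equal to $1$ for $\|\sigma\|_*\le0.9\eps$ and to $0$ for $\|\sigma\|_*\ge\eps$. Define
$$
H'=\widetilde H-E^*-\chi_0W,\qquad D_i=\nabla_i+\nabla_iU,\qquad\cL=\sum_iD_i^*D_i .
$$
Then $H'=\cL$ where $\|\sigma\|_*\le0.9\eps$. Proposition~\ref{prop:fields} applies to $H'$. Cutting off the ground state therefore shows that $H'$ is nonnegative up to a negligible error. By \eqref{eq:uv} and \eqref{eq:W}, in each momentum sector the eigenvalues of $H'$ and of $H-E^*$ below $M$ agree up to $C\eps$. Let $\Pi=1(H'\le M)$.

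For a configuration $X'$ of $m-1$ particles put
\begin{equation}\label{eq:a}
a(x;X')=\frac{\Phi(x,X')}{\Phi(X')}=\exp\Bigl(-\int_0^1\cU'(x)\big|_{\mu_{X'}+t\delta_x/n}\,dt\Bigr).
\end{equation}
We shall need $a\approx1$. The gradient bound \eqref{eq:ker1} does not give this in a large box.

\begin{lm}\label{lm:theta}
For each fixed $t>0$, the operator $1(\Theta>t)\Pi$ has negligible norm.
\end{lm}
\begin{proof}
We may assume that $\Pi\ne0$. Put $\gamma=t\eps^{1/2}/4$. Regard $\cU'$ as a periodic function on $\R^3$, and let $o_s$ be its oscillation on the ball $Q_s=\{|x|\le s\}$.

Suppose that $\|\sigma\|_*\le\eps$ and $\|\cU'\|_\infty>4\gamma$. Since $\cU'$ has mean zero, there is a first integer $s\le L+3$ with $o_s\ge4\gamma$. By \eqref{eq:ker1} there are $y,y'\in\Z^3\cap Q_{s-1}$ such that
\begin{equation}\label{eq:event}
o_s\le1,\qquad\cU'(y)-\cU'(y')\ge3\gamma .
\end{equation}
There are only $N^C$ triples $(s,y,y')$, so it is enough to treat one of them.

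Let $\psi\in\cH_m$ be normalized and supported where $\|\sigma\|_*\le\eps/2$, $o_s\le2$ and $\cU'(y)-\cU'(y')\ge\gamma$. Fix $X'$ with $\psi(\cdot,X')\ne0$. By \eqref{eq:ker1}--\eqref{eq:a}, the oscillation of $\log a$ on $Q_s$ is at most $3$. Moreover, the values of $a$ on the unit ball around $y'$ exceed those on the unit ball around $y$ by a factor $e^{\gamma/2}$. Let $\|\cdot\|_y$ be the norm in $L^2(\eta(x-y)dx)$. The Sobolev--Poincar\'e inequality on $Q_s$ has a constant independent of $s$. Applied to $\psi/a$ it gives
$$
\|\psi(\cdot,X')\|_{y'}\ge e^{\gamma/2}\|\psi(\cdot,X')\|_y-C\|D_1\psi(\cdot,X')\|_2 .
$$
On the other hand $(m/n)\int\|\psi\|_y^2\,dX'=(\psi,\mu_1(y)\psi)=1+O(\eps)$, and the same holds at $y'$. Hence
$$
(\psi,H'\psi)=m\|D_1\psi\|^2\ge cn\gamma^2 .
$$
By \eqref{eq:ker2}, $\sum_i|\nabla_i\cU'(x)|^2\le\ell^C/n$ for each fixed $x$. We may therefore apply Lemma~\ref{lm:agmon} with $B=cn\gamma^2$ and $S$ a product of cutoffs in the three conditions above. The gradient of the cutoff in $\|\sigma\|_*$ is supported in a region that is negligible by Proposition~\ref{prop:fields}. Thus the region \eqref{eq:event} is negligible.
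\end{proof}

\section{The excitation spectrum at high density}\label{sec:spectrum}

Put $\delta=\eps^{1/10}$. Let $\fh$ be the space of gradient fields in $L^2(\Lambda;\mathbb C^3)$. It has one basis vector for each $k\ne0$, and $H_{\rm F}$ is the second quantization of the multiplier $\omega$ on $\fh$.

\subsection{The Witten Laplacian}

Let $d\psi=(D_i\psi)_i$. On vector fields on $\Lambda^m$ let $\square=\cL+2\nabla^2U$. For the $3m$ coordinates $\alpha,\alpha'$ we have $[D_\alpha,D_{\alpha'}^*]=2\partial_\alpha\partial_{\alpha'}U$. Hence
\begin{equation}\label{eq:witten}
\square d=d\cL,\qquad(g,\square g)=\|d^*g\|^2+\frac12\sum_{\alpha,\alpha'}\|D_\alpha g_{\alpha'}-D_{\alpha'}g_\alpha\|^2 .
\end{equation}
To $g(x;X')\in\fh\otimes\cH_{m-1}$ we associate the vector field
$$
(Ig)_i(X)=m^{-1/2}a(x_i;X_i)\,g(x_i;X_i),
$$
where $X_i$ is $X$ without $x_i$. Where $\Theta\le3/4$ we have $|\log a|\le\eps^{1/2}$, so $I$ is nearly isometric there.

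\begin{lm}\label{lm:key}
Let $g\in\fh\otimes\cH_{m-1}$ be smooth and supported where $\Theta(X')\le1/2$. Then
$$
\|\square Ig-I(\omega+\cL)g\|\le\delta\,(g,(\omega+\cL)g)^{1/2}.
$$
\end{lm}
\begin{proof}
Normalize so that $(g,(\omega+\cL)g)=1$. All terms below vanish unless $\Theta\le3/4$. With $\cL$ and $D_j$ on the right referring to $X'$, we have
$$
a^{-1}\cL(ag)=(\cL-\Delta_x)g-2\nabla_x\log a\cdot\nabla_xg-2\sum_j\nabla_j\log a\cdot D_jg .
$$
The last two terms have norm at most $\ell^C\eps$, by \eqref{eq:ker1}--\eqref{eq:a}. The part of $\nabla^2U$ coming from $\cV$ has norm at most $\ell^C\eps$, by \eqref{eq:ker1} and Schur's test. The part of $2\nabla^2U$ coming from $\cU_2$ maps a field $(e_i)$ to the field
\begin{equation}\label{eq:hess}
\frac2n\sum_{j\ne i}\nabla^2u(x_i-x_j)(e_i-e_j).
\end{equation}
Let $q=\eps^{-1/8}$, and split $u=u_<+u_>$ with $\hat u_<=\zeta(k/q)\hat u$.

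A dyadic decomposition gives $|\nabla^2u_>(x)|\le C|x|^{-1}(1+q|x|)^{-10}$. If $\sigma$ is smoothly cut off to frequencies of order at most $q'$, with $1\le q'\le N$, it is bounded by $Cq'^3\eps$. The density averaged on the scale $1/q$ is thus bounded, and $\int(1+q|x-y|)^{-10}d\mu(y)\le Cq^{-3}$. By Cauchy--Schwarz and Hardy's inequality in $x$, the contribution of $u_>$ to \eqref{eq:hess} has norm at most $Cq^{-3/2}$.

Let $\mathsf k=-2\nabla^2u_<$. Its entries are sums of atoms with total coefficient at most $C\ell q$. Hence all its $L^p$ norms, and $\int|\mathsf k(x-y)|d\mu(y)$, are at most $C\ell q$. The coefficient of $e_i$ in \eqref{eq:hess} is $-\mathsf k*\sigma(x_i)+\mathsf k(0)/n=O(\ell q\eps)$.

There remain the terms with $e_j$. Put
$$
F(x,y;X'')=g(x;y,X'')/a(y;X''),
$$
and let $X_{1j}$ be $X$ without $x_1$ and $x_j$. After division by $m^{-1/2}a(x_1;X_1)$, the first component of these terms is
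\begin{equation}\label{eq:main}
\frac1n\sum_{j\ge2}\mathsf k(x_1-x_j)\,a(x_j;X_{1j})\,F(x_j,x_1;X_{1j}).
\end{equation}
We have $\|\nabla_xF\|^2+m\|\nabla_yF\|^2\le C$. Let $P=\zeta(-i\nabla_x/q^2)$. We wish to replace $F(x_j,x_1)$ by $(PF)(x_j,x_j)$. By Cauchy--Schwarz, the squared norm of the error is at most
$$
C\ell q\,\frac mn\int|\mathsf k(x_1-x_2)|\,|F(x_2,x_1)-(PF)(x_2,x_2)|^2\,dX .
$$
Let $\bar F$ be the mean of $F$ over $y$. We write the difference as
$$
(F-\bar F)(x_2,x_1)+(1-P)\bar F(x_2)-P(F-\bar F)(x_2,x_2).
$$
For the first and third terms we use $\|F-\bar F\|_{L^6(dy)}\le C\|\nabla_yF\|_{L^2(dy)}$. The kernel of $P$ has $L^1$ norm at most $C$ and $L^{3/2}$ norm at most $Cq^2$. These terms therefore contribute at most $C\ell^2q^4/n$. For the second term we use $m/n\le L^3$ and $L^3\|\nabla_x\bar F\|^2\le\|\nabla_xF\|^2$. It contributes at most $C\ell^2q^{-2}$.

After the replacement, \eqref{eq:main} becomes
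$$
\frac1n\sum_{j\ge2}\mathsf k(x_1-x_j)(Pg)(x_j;X_1)=\nu\,\mathsf k*g+\mathsf k*(\sigma Pg),
$$
where $\nu$ and $\sigma$ belong to $X_1$. Only frequencies of $\sigma$ below $4q^2$ enter, and $|\hat{\mathsf k}|\le1$. The last term thus has norm at most $Cq^6\eps$. On gradient fields, $\mathsf k*$ is the multiplier $(\omega-|k|^2)\zeta(k/q)=\omega-|k|^2+O(q^{-2})$. All the errors are $o(\delta)$.
\end{proof}

\subsection{The annihilation operator}

Let $\chi$ be a cutoff equal to $1$ for $\Theta\le1/4$ and to $0$ for $\Theta\ge1/2$. Define operators from $\cH_m$ to $\fh\otimes\cH_{m-1}$ by
$$
(A\psi)(x;X')=\sqrt m\,\chi(X')\nabla_x\frac{\psi(x,X')}{a(x;X')},\qquad b=A\Pi .
$$
They commute with translations. On $\fh^{\otimes i}\otimes\cH_m$ they act on the last factor. On such a space, $\HH$ denotes the sum of $H'$ and the $i$ copies of $\omega$, and $\sF$ exchanges the last two copies of $\fh$. We write $\approx$ for equality up to $C\delta$ in norm. Constants may now depend on $M$.

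\begin{lm}\label{lm:ccr}
We have
$$
b^*b\approx H'\Pi,\qquad\HH b\approx bH',\qquad\sF bb\approx bb,
$$
and $bb^*\approx\omega+b^*\sF b$ on the spectral subspace $\HH\le M-2$.
\end{lm}
\begin{proof}
Call a family of vectors \emph{tame} if each Sobolev norm is bounded by a power of $N$, and the restriction to $\{\Theta>t\}$ is negligible for each fixed $t>0$. Unit vectors in the range of $\Pi$ are tame by Lemma~\ref{lm:theta}. The operators used below preserve tameness. By interpolation, cutoffs in $\Theta$ can be inserted or removed on tame vectors, and $H'$ can be exchanged with $\cL$, with errors that are negligible in every Sobolev norm. We omit such errors.

For tame $\psi$ we have $IA\psi=d\psi$, so
\begin{equation}\label{eq:AA}
\|A\psi\|^2=(1+O(\delta))(\psi,H'\psi).
\end{equation}
This gives the first relation. By \eqref{eq:witten} and Lemma~\ref{lm:key},
$$
\|\HH b\psi-bH'\psi\|\le C\delta(b\psi,\HH b\psi)^{1/2}.
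$$
Pairing with $b\psi$ shows that $(b\psi,\HH b\psi)\le C\|\psi\|^2$. This gives the second relation.

On the range of $1-\Pi$ in $\fh\otimes\cH_{m-1}$ we have $\HH\ge M+1$. Lemma~\ref{lm:sylv} gives $(1-\Pi)b\approx0$, and then the second relation gives $\HH(1-\Pi)b\approx0$. Thus $bb\approx AA\Pi$ by \eqref{eq:AA}. Apart from cutoffs,
$$
AA\psi=\sqrt{m(m-1)}\,\Phi(X'')\nabla_1\nabla_2(\psi/\Phi),
$$
which is invariant under $\sF$. This gives the third relation.

For the last relation let $g$ be a unit vector with $\HH\le M-1$, and put $A^\dagger g=d^*I\chi g$. Apply \eqref{eq:witten} to $I\chi g$. Terms in which $\alpha,\alpha'$ belong to the same particle vanish, because $g$ is a gradient in $x$. The other terms sum to $\frac12\|(1-\sF)bg\|^2+O(\delta)$. By Lemma~\ref{lm:key} and \eqref{eq:AA},
$$
\|A^\dagger g\|^2\approx(g,\HH g)-\tfrac12\|(1-\sF)bg\|^2\approx(g,\omega g)+(bg,\sF bg).
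$$
Since $(\psi,A^\dagger g)=(A\psi,a^2g)$, we have $\Pi A^\dagger g\approx b^*g$.

We show that $(1-\Pi)A^\dagger g\approx0$. Choose $g$ so that $\psi=(1-\Pi)A^\dagger g$ has maximal norm. Using $\cL d^*=d^*\square$ and Lemma~\ref{lm:key},
$$
(\psi,H'\psi)=(\psi,H'A^\dagger g)\le(M-1)\|\psi\|^2+C\delta(\psi,H'\psi)^{1/2}.
$$
The left side is at least $M\|\psi\|^2$, so $\psi\approx0$.

Hence the compression of $bb^*-\min\{\omega,M\}-b^*\sF b$ to $\HH\le M-1$ is $\approx0$. The commutator of this operator with $\HH$ is also $\approx0$. The last relation now follows from Lemma~\ref{lm:sylv}.
\end{proof}

\subsection{The uniqueness of the vacuum}

The operator $H'$ has no eigenvalue $\lambda\in[1/4,1/2]$. Indeed, a normalized eigenvector would satisfy $\|b\psi\|^2\ge1/5$ and $(\HH-\lambda)b\psi\approx0$, while $\HH\ge1-o(1)$. It follows that $3/8$ is not an eigenvalue of $H-E^*$.

Now decrease $L$ to $1$, keeping $N$ and $m$ fixed. Then $n$ increases, so our assumptions remain valid. The eigenvalues of $H-E^*$ vary continuously, and the number of them below $3/8$ is therefore constant.

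At $L=1$ we have $n=N$. We also have $\sum_{k\ne0}|k|^{-4}\le1$ and, from the heat kernel representation, $G\ge-2$. Let $\cN_+$ count the particles with nonzero momentum. Let $P_0$ be the two-particle projection onto the constants. Then $P_0GP_0=0$, and the terms $(1-P_0)G(1-P_0)$ contribute at least $-\cN_+$ to $V$. The rest of $V$ is
$$
\frac1{4N}\sum_{k\ne0}|k|^{-2}(a_k^*a_{-k}^*a_0a_0+{\rm h.c.})\ge-\cN_+-1,
$$
where the $a_k$ are the annihilation operators of the particles. Thus $H\ge(4\pi^2-2)\cN_+-1$, and its second eigenvalue exceeds $30$. Its first eigenvalue is at most $0$, and $|E^*|\le1/100$.

We conclude that, for all allowed $L$, the operator $H'$ has exactly one eigenvalue below $1/2$. Its normalized eigenvector $\Omega$ is positive and has momentum zero. By Lemma~\ref{lm:ccr}, $b\Omega\approx0$ and the eigenvalue is $O(\delta)$. In particular $E_N=E^*+O(\delta)$.

\subsection{The proof of Theorem~\ref{thm:foldy}}

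Define a map from $\cH_N$ to the Fock space over $\fh$ by
$$
\mathcal J\psi=\bigoplus_{i=0}^M{\rm Sym}\,(\Omega,b^i\psi)_{\cH_{N-i}} .
$$
It preserves momentum. By Lemma~\ref{lm:ccr} we have $H_{\rm F}\mathcal J\approx\mathcal JH'$, and the symmetrization may be omitted up to $O(\delta)$. We show that both $\mathcal J$ and $\mathcal J^*$ are bounded below at low energy.

Let $\psi=\Pi\psi$ be normalized. We have $\Pi b^i\psi\approx b^i\psi$, and the rest of the spectrum of $H'$ above $\Omega$ lies in $[1/2,\infty)$. The first relation of Lemma~\ref{lm:ccr} therefore gives
$$
\|b^i\psi\|^2\le\|(\Omega,b^i\psi)\|^2+2\|b^{i+1}\psi\|^2+C\delta .
$$
Moreover $b^{M+1}\psi\approx0$ by Lemma~\ref{lm:sylv}, since $\omega\ge1$. Hence $\|\mathcal J\psi\|\ge c$.

Conversely, let $g\in\fh^{\otimes j}$ be symmetric and normalized, in the spectral subspace $H_{\rm F}\le M-3$. Put $v_j=g\otimes\Omega$, and $v_i=b^*v_{i+1}$ for $i<j$. Then $v_0=\mathcal J^*g$. Each $v_i$ is symmetric in its $i$ copies of $\fh$. By Lemma~\ref{lm:sylv} it lies within $C\delta$ of the subspace $\HH\le M-2$. Let $\omega_i$ denote $\min\{\omega,M\}$ acting on the $i$th copy. We claim that
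$$
bv_i\approx(j-i)\,\omega_{i+1}v_{i+1}.
$$
For $i=j$ this says that $b\Omega\approx0$. The step from $i+1$ to $i$ is
$$
bv_i=bb^*v_{i+1}\approx\omega_{i+1}v_{i+1}+(j-i-1)\,b^*\sF\omega_{i+2}v_{i+2}=(j-i)\,\omega_{i+1}v_{i+1}.
$$
Since $(\Omega,v_i)\approx0$ for $i<j$, we obtain $\mathcal J\mathcal J^*g\approx j!\,\omega_1\cdots\omega_j\,g$. Thus $\|\mathcal J^*g\|\ge\frac12\|g\|$ on the whole subspace $H_{\rm F}\le M-3$.

Let $\lambda\le M-3$, and let $C_1$ be a large constant. By Lemma~\ref{lm:sylv}, the operator $1(H_{\rm F}\le\lambda+C_1\delta)\mathcal J$ is injective on the subspace $H'\le\lambda$. Likewise $1(H'\le\lambda+C_1\delta)\mathcal J^*$ is injective on the subspace $H_{\rm F}\le\lambda$. Counting dimensions in each momentum sector, we see that the $j$th eigenvalues of $H'$ and $H_{\rm F}$ differ by at most $C_1\delta$ whenever one of them is at most $M-3$.

The eigenvalues of $H'$ in this range differ from those of $H-E_N$ by $O(\delta)$. Recall that $M$ is arbitrary, that $\delta=n^{-10^{-4}}$, and that $n$ is proportional to $\rho^{1/4}$. Theorem~\ref{thm:foldy} follows for any $\vartheta<\frac14\min\{c_0,10^{-4}\}$.

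\appendix
\section{Two lemmas on spectral subspaces}\label{sec:app}

The first lemma is a version of Agmon's estimate \cite{Ag} in which the dimension of the subspace does not appear.

\begin{lm}\label{lm:agmon}
Let $H'$ be a Schr\"odinger operator on $\cH_m$ with ground state energy $E'$, and let $\Pi'=1(H'\le E'+M+1)$. Let $0\le S\le1$ be a symmetric function with $|\nabla S|\le N^C$. Suppose that $H'-E'\ge B\ge2(M+1)$ on functions supported in $\{S>0\}$. Suppose also that $|\nabla S|^2\le n^{-1/10}B$ outside a set $Z$ for which $\|1_Z\Pi'\|$ is negligible. Then $\|1(S=1)\Pi'\|$ is negligible.
\end{lm}
\begin{proof}
Let $k=\lceil n^{1/30}\rceil$, and put $\chi_j=\min\{1,(kS-j)_+\}$ for $0\le j<k$. For $\psi$ in the range of $\Pi'$,
$$
B\|\chi_j\psi\|^2\le{\rm Re}\,(\chi_j\psi,\chi_j(H'-E')\psi)+\bigl\||\nabla\chi_j|\psi\bigr\|^2 .
$$
The vector $(H'-E')\psi$ is again in the range of $\Pi'$, and $\chi_{j-1}=1$ on the support of $\chi_j$. Hence, up to a negligible error,
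$$
(B-M-1)\|\chi_j\Pi'\|^2\le k^2n^{-1/10}B\,\|\chi_{j-1}\Pi'\|^2 .
$$
So each step reduces the norm by at least a factor $2$. Since $c_0<1/30$, the number $2^{-k}$ is negligible.
\end{proof}

The second lemma is the standard bound for Sylvester's equation.

\begin{lm}\label{lm:sylv}
Let $H_1,H_2$ be self-adjoint and bounded below, let $T$ be bounded, and let $s>0$. Then for every $\lambda$,
$$
\|1(H_1\ge\lambda+s)\,T\,1(H_2\le\lambda)\|\le s^{-1}\|H_1T-TH_2\| .
$$
\end{lm}
\begin{proof}
Let $T'$ be the operator on the left. Then
$$
T'=\int_0^\infty e^{-tH_1}(H_1T'-T'H_2)e^{tH_2}\,dt,
$$
and the integrand has norm at most $e^{-ts}\|H_1T-TH_2\|$.
\end{proof}

\end{document}
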